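# A constructive simplicial model of univalent foundations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model of homotopy type theory in simplicial sets without excluded middle or choice. Its types are the fibrations of a Quillen model structure that has the weak equivalences of Henry's constructive Kan–Quillen model structure, and in which every object is cofibrant. Classically these are exactly the Kan fibrations. The construction extends to simplicial presheaves and their left exact localizations. This gives a constructive version of Shulman's theorem that all ∞-toposes have strict univalent universes, with universes closed under pushouts.

## 1. Introduction

Voevodsky's model of univalent type theory interprets types as Kan fibrations, using excluded middle and choice [KL]. Whether it has a constructive version has been asked since its discovery around 2006; see the introduction of [GH]. This question is the stated motivation for Henry's constructive Kan–Quillen model structure [H].

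### Previous results

- Bezem, Coquand and Parmann showed that closure of Kan complexes under exponentials is not constructively provable [BCP]. So the notion of fibration, or the interpretation of Π, must change.
- Gambino and Sattler's *uniform* fibrations are closed under Π [GS]. Their structure is not local, which blocks the construction of universes [BF, Appendix D].
- Van den Berg and Faber's *effective* Kan fibrations are local and closed under Π [BF]. That work obtains neither a fibrant univalent universe nor a model structure.
- Using the model structure of [H] (see also [GSS]), Gambino and Henry interpret the type formers and a univalent universe in cofibrant simplicial sets [GH]. Their operations are not strictly stable under substitution, so they do not obtain a model.
- Constructive models exist in cubical sets [CCHM], and that of [ACCRS] classically presents spaces. Sattler has announced a modal submodel of a cubical model that presents spaces constructively [Sa]. Coquand, Höfer and Sattler build cubical sheaf models and conjecture that they present higher sheaves [CHS].
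- Classically, Shulman constructed strict univalent universes for all Grothendieck ∞-toposes [Sh]. That paper leaves open their closure under higher inductive types.

### New results

By a *model of HoTT* we mean a category with families having the following structure, all strictly stable under substitution:

- Π, Σ and 1, with judgmental β and η, and function extensionality;
- identity types, 0, +, ℕ and W-types, with their judgmental computation rules;
- homotopy pushouts, computing judgmentally on points and propositionally on paths;
- a cumulative sequence of univalent universes, each strictly closed under these operations.

The metatheory is CZF with a sequence $V_0\in V_1\in\cdots$ of inaccessible sets closed under W-types. As in [H], "for every $x$ there is a $y$" means that we construct a function. In particular, lifting properties come with chosen lifts.

**Theorem A.**

1. Simplicial sets carry a proper cartesian model structure whose weak equivalences are Henry's and whose cofibrations are all levelwise decidable monomorphisms. The identity functor is a Quillen equivalence from Henry's model structure to this one.
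2. There is a model of HoTT whose contexts are all simplicial sets and whose types are these fibrations, with fibres in some $V_i$ and with the structure of Definition 4.1. Its Π and Σ are the ordinary ones of simplicial sets. A map of types is an equivalence in the model if and only if it is a weak equivalence.
3. Assuming excluded middle and choice, the model structure is the Kan–Quillen model structure.

**Theorem B.** Let $\mathcal C\in V_0$ be a simplicially enriched category.

1. Simplicial presheaves on $\mathcal C$ carry a proper cartesian model structure with the objectwise weak equivalences, whose cofibrations are the levelwise decidable monomorphisms.
2. For every map $\ell$ of $V_0$-small simplicial presheaves, the fibrations that are $\ell$-sheaves (§7) are the types of a model of HoTT, with the same conventions.
3. Assuming excluded middle and choice, the closed types present, up to the size bound, the left exact localization of presheaves of spaces on $\mathcal C$ generated by $\ell$. Every Grothendieck ∞-topos with a $V_0$-small presentation arises in this way.

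### The idea

Call a map of simplicial sets *weak* if it respects faces but not necessarily degeneracies. Weak maps can be built by induction on dimension without deciding whether a simplex is degenerate. Our fibrations are Kan fibrations with an operation that turns weak simplices into strict ones. This structure is local, and it implies uniform filling.

The form of the definition follows Shulman's description of injective fibrations [Sh]. Our functor $T$ plays the role of a descent data operation of Coquand, Ruch and Sattler [CRS], and Lemma 4.3 and the last step of Proposition 6.1 adapt their arguments. The use of such an operation to obtain the correct constructive homotopy theory is due to Sattler [Sa]. Those constructions start from a setting that already has univalent universes. Here $T$ is what makes the universe exist.

For Theorem A, the reader can take $\mathcal C=1$, ignore all arrows of $\mathcal C$, and skip §7, taking $J=\emptyset$ in §8.

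## 2. Preliminaries

We use two results of Henry.

**(H1)** [H, Theorem 1.1] Simplicial sets have a proper cartesian model structure. Its fibrations and trivial fibrations are the maps with lifts against horn inclusions and boundary inclusions respectively. Its cofibrations are certain levelwise decidable monomorphisms.

**(H2)** [H, 2.1.2 and Definition 2.2.3] There is a class of maps of semisimplicial sets, called equivalences, which contains the isomorphisms and satisfies 2-out-of-3 and 2-out-of-6. A simplicial map is a weak equivalence if and only if its underlying semisimplicial map is an equivalence.

By (H1), $K\times-$ preserves weak equivalences for every simplicial set $K$. Indeed, products preserve trivial fibrations, so one may replace all objects cofibrantly.

**Presheaves.** Let $\mathcal C_k$ be the category whose arrows are the $k$-simplices of the hom-objects of $\mathcal C$. The category $\mathcal E$ of simplicial presheaves on $\mathcal C$ is an ordinary presheaf category. Its representables are
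$$\mathbf y(d)=\mathcal C(-,c)\times\Delta[n],\qquad d=(c,n),$$
and $X(d)=X(c)_n$. We write $x\cdot b$ for the action of a simplicial operator. We write $x|_{c'}$ for the action of an arrow with source $c'$ that is clear from the context. Let $I$ be the constant presheaf $\Delta[1]$, with its lattice operations $\wedge,\vee$.

A *family* $A$ over $\Gamma$ is a presheaf on the category of elements of $\Gamma$. We also regard it as a map $\Gamma.A\to\Gamma$, and write $A[g]$ for substitution along $g$. Maps and homotopies of families are fibrewise. The family of fibrewise paths is $PA$.

A map in $\mathcal E$ is *Kan*, *Kan-trivial*, or a *weak equivalence* if it is objectwise a fibration, trivial fibration, or weak equivalence in the sense of (H1). Two standard consequences of (H1) are:

**(K1)** If $X\to Y$ is Kan, then both endpoint maps $X^I\to X\times_YY^I$ are Kan-trivial.

**(K2)** Let $f:A\to B$ be a weak equivalence of Kan families. Put $N=A\times_BPB$, with endpoint maps $q_0:N\to A$, $q_1:N\to B$, and inclusion of constant paths $s:A\to N$. Then $q_0s=\mathrm{id}$, $q_1s=f$, and $q_1$ is Kan-trivial.

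**Cofibrations.** From now on, a *cofibration* is a levelwise decidable monomorphism. A *trivial fibration* is a map with lifts against all cofibrations.

Every map $f:X\to Y$ factors functorially as
$$X\xrightarrow{\,j\,}L(f)\xrightarrow{\,\pi\,}Y.$$
An element of $L(f)(d)$ consists of $y\in Y(d)$, a decidable sieve $\varphi\subseteq\mathbf y(d)$, and a lift $\varphi\to X$ of $y|_\varphi$. The map $j$ is the inclusion of the part where $\varphi$ is the maximal sieve $\top$, so it is a cofibration. The map $\pi$ is a trivial fibration because cofibrations compose. Thus $f$ is a trivial fibration exactly when $j$ has a retraction over $Y$, which is a set-sized condition.

A map is *uniform* if it has lifts against
$$Z'\times I\ \cup\ Z\times\{e\}\ \subseteq\ Z\times I\tag{1}$$
for all cofibrations $Z'\subseteq Z$ and $e\in\{0,1\}$. Equivalently, the two maps in (K1) are trivial fibrations.

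**Lemma 2.1** (cf. [CCHM, GS]).

(a) Trivial fibrations are uniform and Kan-trivial. Uniform maps are Kan.

(b) For maps into a uniform family, homotopy is an equivalence relation, and homotopies extend along cofibrations. Two lifts of a homotopy in the base that agree at one end have homotopic other ends.

(c) A map is uniform provided that, for every lifting problem against (1), the given lift on $Z'\times\{1-e\}$ extends to a lift on $Z\times\{1-e\}$.

*Proof.* (a) The maps (1) are cofibrations. So are the products of $\mathcal C(-,c)$ with boundary and horn inclusions. Each horn inclusion is a retract of its pushout product with an endpoint of $I$.

(b) Fill open squares, using (1) for the given cofibration or for $Z\times\partial I\subseteq Z\times I$.

(c) For $e=0$, precompose the problem with $(z,i,k)\mapsto(z,i\wedge k)$. This gives a problem in the direction $k$ for the cofibration $Z'\times I\cup Z\times\{0\}\subseteq Z\times I$. The extension at $k=1$ solves the original problem. For $e=1$ use $\vee$. ∎

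## 3. Weak maps

A *$k$-chain* in $Z\in\mathcal E$ is a pair
$$\sigma=(c_0\to\cdots\to c_k;\ z),$$
where the arrows lie in $\mathcal C_k$ and $z\in Z(c_k)_k$. For $b:[l]\to[k]$, we obtain an $l$-chain $\sigma b$ by applying $b$ to $z$ and to all the arrows, and then forming
$$\sigma b=\big(c_{b(0)}\to\cdots\to c_{b(l)};\ (z\cdot b)|_{c_{b(l)}}\big).$$
This process also gives an arrow $c_0\to c_{b(0)}$ of $\mathcal C_l$. We have $(\sigma b)b'=\sigma(bb')$, compatibly with these arrows.

A *weak map* $x:Z\rightsquigarrow X$ assigns to each $k$-chain $\sigma$ an element $x_\sigma\in X(c_0)_k$, such that
$$x_\sigma\cdot\delta=x_{\sigma\delta}|_{c_0}\qquad\text{for all injective }\delta.\tag{2}$$
For $\mathcal C=1$ this is a map of the underlying semisimplicial sets.

Let $TX(d)$ be the set of weak maps $\mathbf y(d)\rightsquigarrow X$. The set of $k$-chains is a colimit-preserving functor of $Z$, so maps $Z\to TX$ correspond to weak maps $Z\rightsquigarrow X$. The functor $T$ preserves limits. A strict map $f$ gives the weak map $\sigma\mapsto f(z)|_{c_0}$, and this defines a natural transformation $\eta:X\to TX$.

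Evaluation at the $n$-chain $(c=\cdots=c;\ \mathrm{id})$ of $\mathbf y(c,n)$ defines
$$\varepsilon:TX(c)\to X(c).$$
By (2), this is a *semisimplicial* map. It is natural in $X$, and $\varepsilon\eta=\mathrm{id}$.

**Lemma 3.1.** If $p:X\to Y$ is Kan-trivial, then $Tp$ is a trivial fibration.

*Proof.* Let $Z'\subseteq Z$ be a cofibration, let $y:Z\rightsquigarrow Y$, and let $x:Z'\rightsquigarrow X$ lift its restriction. We extend $x$ by recursion on the dimension $k$ of a chain $\sigma=(c_\bullet;z)$.

If $z\in Z'$, then $x$ is already given on $\sigma$ and all its faces. Otherwise, the elements $x_{\sigma\delta}|_{c_0}$, for proper faces $\delta$, form a map $\partial\Delta[k]\to X(c_0)$ over the boundary of $y_\sigma$. Let $x_\sigma$ be its chosen filler over $y_\sigma$. ∎

**Lemma 3.2.** There is a natural map $\theta:(TX)^I\to T(X^I)$ with $T(\mathrm{ev}_e)\theta=\mathrm{ev}_e$ for $e=0,1$, and $\theta\circ\eta^I=\eta$.

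*Proof.* An element of $(TX)^I(d)$ is a weak map $\omega:\mathbf y(d)\times I\rightsquigarrow X$. Its values $\omega_{\sigma,t}$ are indexed by a $k$-chain $\sigma$ in $\mathbf y(d)$ and a map $t:[k]\to[1]$. We must define a simplicial map
$$\theta(\omega)_\sigma:\Delta[k]\times\Delta[1]\to X(c_0).$$
A simplicial map out of the nerve of $[k]\times[1]$ is the same as a face-compatible assignment on the injective monotone maps $(b,t):[l]\to[k]\times[1]$. For these put
$$\theta(\omega)_\sigma(b,t)=\omega_{\sigma b,t}|_{c_0}.$$
This is face-compatible by (2) for $\omega$. The family $\theta(\omega)$ satisfies (2), because $(\delta b,t)$ is injective whenever $\delta$ and $(b,t)$ are.

The formula is natural in $d$ and $X$. Taking $b=\mathrm{id}$ and $t$ constant gives the endpoint equations. If $\omega$ comes from a strict map, the formula returns the values of that map, which gives the last equation. ∎

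**Proposition 3.3.** If $p:X\to Y$ is Kan, then $Tp$ is uniform.

*Proof.* A problem against (1) consists of compatible maps $g:Z\to(TY)^I$, $u:Z'\to(TX)^I$ and $x:Z\to TX$. The map
$$(x,\theta g):Z\to TX\times_{TY}T(Y^I)=T(X\times_YY^I)$$
has the lift $\theta u:Z'\to T(X^I)$ over $Z'$. By (K1) and Lemma 3.1, this extends to a lift $v:Z\to T(X^I)$. Then $T(\mathrm{ev}_{1-e})v$ is the extension required by Lemma 2.1(c). ∎

The next lemma says that $T$ is idempotent up to homotopy.

**Lemma 3.4.** There are a natural map $\nu:TX\to TTX$ and natural homotopies $H^1$ from $\eta_{TX}$ to $\nu$ and $H^2$ from $\nu$ to $T\eta_X$. Both are constant on the image of $\eta_X$.

*Proof.* An element $y\in TTX(c,n)$ has components $y_{\sigma,\tau}\in X(c'_0)_l$. They are indexed by chains
$$\sigma=(c_0\to\cdots\to c_k\to c;\ a:[k]\to[n]),\qquad
\tau=(c'_0\to\cdots\to c'_l\to c_0;\ b:[l]\to[k])$$
in $\mathbf y(c,n)$ and $\mathbf y(c_0,k)$ respectively. The components satisfy two conditions, for injective $\delta$:

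- (I) $y_{\sigma,\tau}\cdot\delta=y_{\sigma,\tau\delta}|_{c'_0}$;
- (II) $y_{\sigma,(c'_\bullet\to c_0;\ \delta b)}=y_{\sigma\delta,(c'_\bullet\to c_0\to c_{\delta(0)};\ b)}$.

Applying $b$ to the arrows of $\sigma$ gives a string in $\mathcal C_l$,
$$c'_0\to\cdots\to c'_l\to c_0\to\cdots\to c_k\to c,$$
from which the unnamed arrows below are taken. Fix $x\in TX(c,n)$ and $t:[n]\to[1]$.

*The first homotopy.* Let $\rho$ be the $l$-chain in $\mathbf y(c,n)$ with operator $ab$ whose $m$-th object is $c'_m$ if $tab(m)=0$, and $c_{b(m)}$ if $tab(m)=1$. Put
$$H^1(x,t)_{\sigma,\tau}=x_\rho|_{c'_0}.$$
Replacing $\tau$ by $\tau\delta$ replaces $\rho$ by $\rho\delta$, so (I) follows from (2). The two sides of (II) give the same $\rho$ and the same restriction arrow.

For $t=0$ the formula is that of $\eta_{TX}(x)$. For $t=1$ it defines
$$\nu(x)_{\sigma,\tau}=x_{\sigma b}|_{c'_0}.$$

*The second homotopy.* Let $s$ be the monotone surjection out of $[l]$ that identifies distinct $m,m'$ exactly when $b(m)=b(m')$ and $tab(m)=1$. Write $b=b's$, and put
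$$H^2(x,t)_{\sigma,\tau}=(x_{\sigma b'}\cdot s)|_{c'_0}.$$
To check (I), factor $s\delta=\delta's_1$ with $s_1$ surjective and $\delta'$ injective. Then $s_1$ is the surjection attached to $\tau\delta$, and $b\delta=(b'\delta')s_1$. By (2),
$$(x_{\sigma b'}\cdot s\delta)|_{c'_0}=(x_{\sigma b'\delta'}\cdot s_1)|_{c'_0},$$
which is (I). Condition (II) holds because $\delta$ is injective, so its two sides give the same $s$.

For $t=0$ we have $s=\mathrm{id}$, and we get $\nu(x)$. For $t=1$ the map $b'$ is injective, so by (2) we get $(x_\sigma\cdot b)|_{c'_0}=T\eta_X(x)_{\sigma,\tau}$.

Both formulas are natural in $(c,n)$ and $X$. If $x=\eta(x')$, both give $(x'\cdot ab)|_{c'_0}$ for every $t$. ∎

For a family $A$ over $\Gamma$, let $TA$ be the family over $T\Gamma$ whose fibre over $g$ consists of the tuples $x_\sigma\in A(g_\sigma)$ satisfying (2). Thus $T\Gamma.TA\cong T(\Gamma.A)$. Put
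$$DA=(TA)[\eta_\Gamma].$$
This is a family over $\Gamma$, with a map $\eta:A\to DA$.

**Lemma 3.5.** If $A$ is Kan, then $DA$ is uniform and $\eta:A\to DA$ is a weak equivalence.

*Proof.* Uniformity follows from Proposition 3.3. Fix $c$. For $m=1,2$ consider the semisimplicial map
$$h^m:TX(c)\xrightarrow{H^m}(TTX)^I(c)\xrightarrow{\theta}T((TX)^I)(c)\xrightarrow{\varepsilon}(TX)^I(c).$$
The ends of $h^1$ are $\mathrm{id}$ and $\varepsilon\nu$. The ends of $h^2$ are $\varepsilon\nu$ and $\varepsilon\circ T\eta=\eta\varepsilon$.

Both maps are natural in $X$ and send the image of $\eta$ to constant paths. Applied to $\Gamma.A\to\Gamma$, they therefore restrict to semisimplicial maps
$$(\Gamma.DA)(c)\to(\Gamma.PDA)(c).$$
The two evaluations $PDA\to DA$ are Kan-trivial. By (H2) and 2-out-of-3, the maps $h^1$, $\varepsilon\nu$, $h^2$ and $\eta\varepsilon$ on $(\Gamma.DA)(c)$ are in turn equivalences. Since $\varepsilon\eta=\mathrm{id}$, 2-out-of-6 shows that $\eta$ is an equivalence. ∎

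## 4. The model structure

Apply the factorization $L$ to $\eta:A\to DA$, obtaining
$$A\xrightarrow{\,j\,}RA\xrightarrow{\,\pi\,}DA.$$
An element of $RA(\gamma)$ is a weak section of $A[\gamma]$, together with a decidable sieve on which it is strict. Both $D$ and $R$ are functorial in $A$, commute strictly with substitution, and preserve $V_i$-smallness of fibres.

**Definition 4.1.** A *rectified fibration* is a family $A$ with chosen objectwise horn fillers and a retraction $r:RA\to A$ of $j$.

No compatibility between the fillers and $r$ is required. Rectified fibrations are closed under pullback and, by functoriality of $R$, under retracts.

A *homotopy retraction* of $f$ is a map $g$ with a homotopy $gf\sim\mathrm{id}$.

**Lemma 4.2.** A family $A$ is rectified if and only if it is uniform and $\eta:A\to DA$ has a homotopy retraction. Consequently, a uniform family that is a homotopy retract of a rectified one is rectified.

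*Proof.* Suppose $A$ is rectified. Then $DA$ is uniform, hence so are $RA$ and its retract $A$. Equipping $y\in DA$ with the empty sieve $\bot$ gives a map $y\mapsto r(y,\bot)$. It is a homotopy retraction of $\eta$, by the homotopy $(a,i)\mapsto r(\eta a,[i=1])$.

Conversely, let $A$ be uniform and $g\eta\sim\mathrm{id}$. Then $(g\pi)j\sim\mathrm{id}$. Extending this homotopy along the cofibration $j$ deforms $g\pi$ into a strict retraction.

Finally, let $f:A\to B$ and $g:B\to A$ satisfy $gf\sim\mathrm{id}$. If $g'$ is a homotopy retraction of $\eta_B$, then $g\circ g'\circ Df$ is one of $\eta_A$. ∎

**Lemma 4.3.** If $A$ is Kan over $\Gamma$, then $TA$ is rectified over $T\Gamma$. Hence $DA$ and $RA$ are rectified over $\Gamma$.

*Proof.* By Proposition 3.3 and Lemma 2.1(a), both $TA$ and $TTA$ are uniform. Each of the transformations $g\in\{\eta_T,\nu,T\eta\}$ induces a map of families over $T\Gamma$,
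$$g_A:TA\to(TTA)[g_\Gamma].$$
For $g=\eta_T$ this is $\eta:TA\to D(TA)$, and we must find a homotopy retraction of it.

For $g=T\eta$, the map $g_A$ is $Tf$, where $f$ is the weak equivalence $A\to DA$. Factor $f=q_1s$ as in (K2). By Lemma 3.1, $Tq_1$ is a trivial fibration, so it has a section $v$ with $v\circ Tq_1\sim\mathrm{id}$. Then $Tq_0\circ v$ is a homotopy retraction of $Tf$.

Now let $H$ be one of the homotopies of Lemma 3.4, from $g$ to $g'$. The family $E=(TTA)[H_\Gamma]$ is uniform over $T\Gamma\times I$. Lifting along $I$, starting from the identity of $E_0$, gives a map $m:E_0\to E_1$. The homotopy $H_{\Gamma.A}$ is another lift, from $g_A$ to $g'_A$. So $mg_A\sim g'_A$ by Lemma 2.1(b). If $g'_A$ has a homotopy retraction, then so does $g_A$. Apply this to $H^2$ and then to $H^1$.

The family $DA$ is a pullback of $TA$. The family $RA$ is uniform and is a homotopy retract of $DA$. ∎

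**Lemma 4.4.** A map is a trivial fibration if and only if it is rectified and a weak equivalence.

*Proof.* A trivial fibration is Kan-trivial and lifts against $j$. Conversely, a rectified weak equivalence $A\to\Gamma$ is Kan-trivial by (H1). By Lemma 3.1, $DA\to\Gamma$ is a trivial fibration. Hence so are $RA\to\Gamma$ and its retract $A\to\Gamma$. ∎

**Lemma 4.5.** Let $f:A\to Y$ be a cofibration and a weak equivalence between Kan families over $\Gamma$. Then $f$ lifts against all rectified fibrations.

*Proof.* After pulling back, we are given a rectified family $B$ over the total space of $Y$, and a section $b$ of $B$ over $A$. We must extend $b$ to $Y$.

Take $N,q_0,q_1,s$ as in (K2). Since $B$ is uniform, we can lift the tautological homotopy from $fq_0$ to $q_1$, starting at $bq_0$. Its other end is a map $b':N\to B$ over $q_1$, and $b's\sim b$ over $Y$.

Now regard $N$ as a family over $Y$ through $q_1$, and apply $R$ over $Y$. As $N$ is Kan-trivial, Lemma 3.1 shows that $RN\to Y$ is a trivial fibration. So $js:A\to RN$ extends to a section $v:Y\to RN$. The section
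$$Y\xrightarrow{v}RN\xrightarrow{Rb'}RB\xrightarrow{r}B$$
restricts to $b's$ on $A$. Extending the homotopy $b's\sim b$ along $f$ gives a section that restricts to $b$. ∎

**Theorem 4.6.** The cofibrations, weak equivalences and rectified fibrations form a proper cartesian model structure on $\mathcal E$.

*Proof.* The three classes are closed under retracts, and weak equivalences satisfy 2-out-of-3. The factorization $L$ and Lemma 4.4 give one factorization axiom and one lifting axiom.

For the others, take a map $X\to\Gamma$ and apply the small object argument to the maps
$$\mathcal C(-,c)\times\Lambda^k[n]\to\mathcal C(-,c)\times\Delta[n].$$
After $\omega$ steps we get $X\to A\to\Gamma$. Each stage is a cofibration, so each horn in $A$ lies in a least stage. This gives $A$ chosen fillers. The map $X\to A$ is a cofibration and lifts against all Kan maps.

It is also a weak equivalence. For $\mathcal C=1$ this follows from (H1), and we first complete the proof in that case. For general $\mathcal C$, the map is objectwise a cell complex of maps $K\times\Lambda^k[n]\to K\times\Delta[n]$. These are trivial cofibrations in the model structure for $\mathcal C=1$, so the claim follows.

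By Lemmas 3.5, 4.3 and 4.5, the composite $X\to A\to RA$ is a cofibration and a weak equivalence, it lifts against rectified fibrations, and $RA\to\Gamma$ is rectified. This is the second factorization.

If $X\to\Gamma$ is itself a cofibration and a weak equivalence, then $RA\to\Gamma$ is a trivial fibration by Lemma 4.4. So $X\to\Gamma$ is a retract of $X\to RA$, which gives the second lifting axiom.

Right properness follows objectwise from (H1). Left properness holds because every object is cofibrant. Pushout products of cofibrations are cofibrations. Since $K\times-$ preserves trivial cofibrations for every $K$, 2-out-of-3 shows that the pushout product is trivial when one factor is. ∎

From now on, *fibration* means rectified fibration.

**Corollary 4.7.**

(a) Pullback along a fibration preserves trivial cofibrations. Pushforward along a fibration preserves fibrations. Pushforward along any map preserves trivial fibrations.

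(b) Let $K\to K'$ be a cofibration between fibrations over $\Gamma$, and let $Z\to X$ be a fibration between objects over $\Gamma$. Then $Z^{K'}\to Z^K\times_{X^K}X^{K'}$ is a fibration, where exponentials are taken over $\Gamma$.

*Proof.* Cofibrations are stable under all pullbacks, so (a) follows from right properness and adjunction. By (a) and 2-out-of-3, the pushout product over $\Gamma$ of $K\to K'$ with a trivial cofibration is a trivial cofibration. Statement (b) is the adjoint form. ∎

## 5. Classifying and extending fibrations

Let $\mathrm{Ty}_i(\Gamma)$ be the set of $V_i$-valued families over $\Gamma$ equipped with the structure of Definition 4.1.

This structure is *local*. Each horn problem lies over a single $\gamma\in\Gamma(d)$, and $RA(\gamma)$ depends only on $A[\gamma]$. So a structure on $A$ is the same as a family of structures on the $A[\gamma]$ that is natural in $\gamma$. Putting $U_i(d)=\mathrm{Ty}_i(\mathbf y(d))$, we obtain a natural bijection
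$$\mathrm{Hom}(\Gamma,U_i)\cong\mathrm{Ty}_i(\Gamma).\tag{3}$$
The presheaf $U_i$ is $V_{i+1}$-valued, and $U_i\subseteq U_{i+1}$. Write $\mathrm{El}$ for the generic fibration over $U_i$.

**Lemma 5.1.** Let $\Gamma'\subseteq\Gamma$ be a cofibration and $A$ a fibration over $\Gamma$. Every structure on $A|_{\Gamma'}$ extends to a structure on $A$.

*Proof.* For horn fillers, decide whether the base simplex lies in $\Gamma'$.

For the retraction, note that $A\to A\cup RA|_{\Gamma'}$ is a pushout of the trivial cofibration $j$ of $A|_{\Gamma'}$. By 2-out-of-3, $A\cup RA|_{\Gamma'}\to RA$ is a trivial cofibration. Lift it against $A\to\Gamma$. ∎

The next construction is Voevodsky's [KL].

**Lemma 5.2.** Let $\Gamma'\subseteq\Gamma$ be a cofibration. Let $B\in\mathrm{Ty}_i(\Gamma)$ and $A'\in\mathrm{Ty}_i(\Gamma')$, and let $w':A'\to B|_{\Gamma'}$ be a weak equivalence. Then there are $A\in\mathrm{Ty}_i(\Gamma)$ and a weak equivalence $w:A\to B$ that restrict exactly to $A'$ and $w'$.

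*Proof.* Let $G$ be pushforward along the inclusion $B|_{\Gamma'}\to B$. Put $A=GA'$, with its map $w$ to $B$. Factor $w'$ as a trivial cofibration $A'\to M'$ followed by a trivial fibration, and put $M=GM'$.

Then $M\to B$ is a trivial fibration, and $M|_{\Gamma'}\cong M'$. Moreover $A\subseteq M$, and a map $Z\to M$ lands in $A$ exactly when it sends $Z|_{\Gamma'}$ into $A'$.

The map $A'\to M'$ is a trivial cofibration between fibrations over $\Gamma'$. So there is a homotopy $k$ from $\mathrm{id}_{M'}$ to a map into $A'$ that is constant on $A'$.

Suppose $Z'\subseteq Z$ is a cofibration and $m:Z\to M$ sends $Z'$ into $A$. The constant homotopy on $Z'$ and the homotopy $km$ on $Z|_{\Gamma'}$ agree on the overlap. They extend to a homotopy on $Z$ starting at $m$. Its other end lands in $A$ and equals $m$ on $Z'$.

We use this twice. First, $A$ satisfies the hypothesis of Lemma 2.1(c): solve the problem in $M$, then deform the solution into $A$. So $A$ is uniform.

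Second, take $m=\mathrm{id}_M$ and $Z'=\emptyset$. We get a homotopy from $\mathrm{id}_M$ to a map into $A$. It carries $A\times I$ into $A$, because over $\Gamma'$ it is $k$. Hence $A\to M$ is a homotopy equivalence. So $w$ is a weak equivalence, and $A$ is a fibration by Lemma 4.2.

An element of $A(\gamma)$ is an element of $B(\gamma)$ together with a lift to $A'$ over the sieve $\gamma^{-1}\Gamma'$. So $A(\gamma)\in V_i$. For $\gamma\in\Gamma'$, which is decidable, replace $A(\gamma)$ by the canonically isomorphic set $A'(\gamma)$. Finally apply Lemma 5.1. ∎

## 6. Type formers and univalent universes

Contexts are the objects of $\mathcal E$. Types over $\Gamma$ are the elements of $\bigcup_i\mathrm{Ty}_i(\Gamma)$, and terms are sections of the underlying families. This is a category with families.

**Strict stability.** We use Voevodsky's method of generic premises. For a rule of type theory, let $G_i(d)$ be the set of its premises in context $\mathbf y(d)$, with all types in $\mathrm{Ty}_i$. By locality, such premises in context $\Gamma$ correspond bijectively to maps $\Gamma\to G_i$. So there are generic premises over $G=\bigcup_iG_i$.

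Whenever a rule requires a fibration structure or a lift, we construct it once over $G$ and define all other instances by substitution. The result is strictly stable and independent of the level. We use this convention for every rule below.

**Π, Σ and 1.** The ordinary presheaf operations are strictly stable, satisfy β and η, and preserve $V_i$-smallness. They preserve fibrations by Theorem 4.6 and Corollary 4.7.

**Identity types.** Following Swan [Sw1], apply $L$ to the inclusion of constant paths:
$$A\xrightarrow{\ \mathrm{refl}\ }\mathrm{Id}_A\longrightarrow PA.$$
The map $PA\to A\times A$ is a fibration by cartesianness, so $\mathrm{Id}_A\to A\times A$ is a fibration. It is strictly stable, and it is small when $A$ is. The map $\mathrm{refl}$ is a cofibration and a weak equivalence. Lifting against it gives the eliminator, with its judgmental computation rule.

Since $\mathrm{Id}_A\to PA$ has a section, two terms are propositionally equal exactly when they are homotopic. All objects are cofibrant, so weak equivalences between fibrations are homotopy equivalences. Hence the equivalences of the type theory are exactly the weak equivalences, and the contractible types are exactly the trivial fibrations. By Corollary 4.7(a), Π preserves contractible types. This implies function extensionality [HoTT, §4.9].

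**Proposition 6.1.** Each $U=U_i$ is fibrant and univalent.

*Proof.* Let $\mathrm{Eq}$ be the context
$$(B:U,\ A:U,\ w:\mathrm{El}\,A\to\mathrm{El}\,B,\ \mathrm{isEquiv}(w)).$$

*The projection $\mathrm{Eq}\to U$ to $B$ is a trivial fibration.* Given a lifting problem against $\Gamma'\subseteq\Gamma$, Lemma 5.2 and (3) extend $A$ and $w$. The type $\mathrm{isEquiv}(w)$ is then an inhabited proposition over $\Gamma$. It is therefore a trivial fibration, and the given term over $\Gamma'$ extends as well.

*$U$ is uniform.* A problem against (1) gives a type $C$ over $Z'\times I$ and a type $B$ over $Z$ extending $C_e$. Both inclusions $C_0,C_1\to C$ are weak equivalences, by right properness. So lifting along $I$ gives a weak equivalence $C_{1-e}\to C_e$. Lemma 5.2 extends $C_{1-e}$ to $Z$, and Lemma 2.1(c) applies.

*$U$ is rectified.* Over the terminal context, $DU=TU$. The family $T\mathrm{El}$ over $TU$ is $V_i$-valued, and it is a fibration by Lemma 4.3. Let $g:TU\to U$ classify it. Then $g\eta$ classifies $D\mathrm{El}$.

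The weak equivalences $\eta:\mathrm{El}\to D\mathrm{El}$ and $\mathrm{id}:D\mathrm{El}\to D\mathrm{El}$ give two lifts of $g\eta$ through the trivial fibration $\mathrm{Eq}\to U$. These lifts are homotopic. Projecting to the coordinate $A$ gives $\mathrm{id}_U\sim g\eta$. By Lemma 4.2, $U$ is fibrant.

The first step now says that $\sum_{A:U}(\mathrm{El}\,A\simeq\mathrm{El}\,B)$ is contractible for every $B:U$. This is equivalent to univalence [HoTT, §5.8]. ∎

By (3), terms of $U_i$ are exactly the types of level $i$. So the universes are cumulative and strictly closed under the operations above.

## 7. Sheaves

Let $\ell$ be a map of $V_0$-small presheaves. The factorization in Theorem 4.6 preserves smallness, so we may replace $\ell$ by a weakly equivalent small fibration $S_0\to J_0$ with $J_0$ fibrant. Define
$$J_{m+1}=\sum_{s:J_m}S_m(s)\times S_m(s),\qquad S_{m+1}(s,x,x')=\mathrm{Id}(x,x').$$
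Let $S\to J$ be the coproduct of the maps $S_m\to J_m$.

By locality, $S\to J$ and $J\to\mathbb N$ are fibrations. The constant presheaf $\mathbb N$ is fibrant by Lemma 4.2, since $\mathbb N^I=\mathbb N=T\mathbb N$. For the last equality, note that every $0$-chain of $\mathbf y(c,n)$ is joined by a $1$-chain to the $0$-chain given by $\mathrm{id}_c$ and the last vertex. Thus $S$ is a family of small types over a small closed type $J$, and every identity type of an $S(s)$ is again a member of the family.

A type $A$ is an *$\ell$-sheaf* if it has a term of the proposition
$$\mathrm{isSheaf}(A)=\prod_{s:J}\mathrm{isEquiv}\big(\mathrm{const}:A\to A^{S(s)}\big).$$
The sheaf model has the same contexts as before. Its types are types equipped with such a term. For the empty map $\ell$ we have $J=\emptyset$, and we recover the model of §6.

The following argument takes place in the type theory of §6; compare [RSS, ABFJ].

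**Lemma 7.1.** Sheaves are closed under 1, Π, Σ and identity types. The type $U_i^\ell=\sum_{A:U_i}\mathrm{isSheaf}(A)$ is a sheaf and a univalent universe.

*Proof.* Fix $s$ and write $K=S(s)$. The operation $(-)^K$ commutes with 1 and Π. For sheaves $A$ and $B$ there are equivalences, compatible with constant maps,
$$\Big(\sum_{a}B(a)\Big)^K\simeq\sum_{f:A^K}\prod_{x}B(fx)\simeq\sum_aB(a)^K\simeq\sum_aB(a),$$
$$(a=a')^K\simeq(\mathrm{const}\,a=\mathrm{const}\,a')\simeq(a=a').$$
This proves the closure properties. The universe $U^\ell_i$ is univalent because $\mathrm{isSheaf}$ is a proposition.

We claim that $\prod_K:(U_i^\ell)^K\to U_i^\ell$ is inverse to $\mathrm{const}$. One composite sends $A$ to $A^K\simeq A$. For the other, let $A:K\to U^\ell_i$ and $x:K$. Each type $x=x'$ belongs to the family $S$, so
$$\prod_{x'}A(x')\simeq\prod_{x'}A(x')^{(x=x')}\simeq A(x).$$
Univalence and function extensionality finish the proof. ∎

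## 8. Inductive types and pushouts

We construct these directly in the sheaf model. The method combines Swan's W-types with reductions [Sw2] with the separation of filling from transport in [CHM].

Factor $S\to J$ as a cofibration $S\subseteq S^+$ followed by a trivial fibration, using $L$. Below, $K\subseteq K'$ ranges over the three inclusions
$$\{0\}\subseteq I,\qquad\{1\}\subseteq I,\qquad S\subseteq S^+.$$
Exponentials are taken over $\Gamma$ in the first two cases and over $\Gamma\times J$ in the third.

Fix $V_i$-valued families $A$ over $\Gamma$ and $C$ over $\Gamma.A$, not necessarily fibrations. An *algebra* is a family $X$ over $\Gamma$ with:

- (a) a map $\sup:\sum_{a:A}X^{C(a)}\to X$;
- (b) a retraction of $j:X\to RX$;
- (c) for each $K\subseteq K'$, a retraction over $X^K$ of $j:X^{K'}\to L(X^{K'}\to X^K)$.

Thus (c) makes $X^{K'}\to X^K$ a trivial fibration. Homomorphisms preserve all the operations.

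**Lemma 8.1.** There is an initial algebra $X$. It is $V_i$-valued, and its construction commutes strictly with substitution.

*Proof.* Over $\gamma\in\Gamma(d)$, each operation takes a *shape* $\omega$ and a map $u:E_\omega\to X[\gamma]$, where $E_\omega$ is a small family over $\mathbf y(d)$. It returns an element $\mathrm{op}(\omega,u)\in X(\gamma)$, naturally in $\gamma$. The shapes and arities are as follows.

- For (a), the shape is $a\in A(\gamma)$, and $E_\omega=C[\gamma,a]$.
- For (b), the shape is a decidable sieve $\varphi$. An element of $RX(\gamma)$ with this sieve is a small tuple of elements of $X[\gamma]$, subject to equations between their restrictions. Let $E_\omega$ be presented by these generators and relations.
- For (c), the shape consists of a decidable sieve $\varphi$, an element $s\in J(d)$ in the third case, and an element $z$ of $K'$ at stage $d$. The arity is $K\cup(\varphi\times K')$, formed over $\mathbf y(d)$.

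For $g:d'\to d$, restriction gives a shape $\omega g$ and a map $E_{\omega g}\to E_\omega[g]$, functorially in $g$. Write $u_g$ for the composite of this map with $u$.

Call a shape *reducible* if $\varphi=\top$ in case (b), or if $\varphi=\top$ or $z\in K$ in case (c). Reducibility is decidable and is preserved by restriction. A reducible shape has a distinguished element $v_\omega\in E_\omega(\mathrm{id}_d)$, natural in $\omega$. The retraction laws say exactly that $\mathrm{op}(\omega,u)=u(v_\omega)$ for reducible $\omega$.

Define well-founded *trees over $\gamma$* as pairs $(\omega,u)$. Here $\omega$ is an irreducible shape over $\gamma$, and $u$ assigns a tree over $\gamma g$ to each $g$ and each $v\in E_\omega(g)$. Put
$$(\omega,u)\cdot g=\begin{cases}(\omega g,u_g)&\text{if }\omega g\text{ is irreducible},\\ u_g(v_{\omega g})&\text{otherwise.}\end{cases}$$
Let $X(\gamma)$ consist of the trees in which every node satisfies $u(v\cdot g)=u(v)\cdot g$. This condition is preserved by restriction. Together with naturality of $v_\omega$, it makes restriction functorial. The set $X(\gamma)$ depends only on the pullback of $(A,C)$ along $\gamma$. It lies in $V_i$ because $V_i$ is closed under W-types.

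Let $\mathrm{op}(\omega,u)$ be $(\omega,u)$ for irreducible $\omega$, and $u(v_\omega)$ otherwise. This makes $X$ an algebra.

A homomorphism $h$ to another algebra must satisfy $h(\omega,u)=\mathrm{op}(\omega,hu)$. Use this as a recursive definition of a partial function, defined when $hu$ is total and natural. By induction on a tree $t$, and by the two cases of the restriction formula, $h$ is defined on every $t\cdot g$ and satisfies $h(t\cdot g)=h(t)\cdot g$. It preserves reducible operations by the retraction laws. So $h$ is the unique homomorphism. ∎

In the rest of this section, $i$ denotes the coordinate of $I$. Over $\Gamma^I\times I$, a subscript $i$ denotes pullback along $(\gamma,i)\mapsto\gamma(i)$. A subscript $e\in\{0,1\}$ denotes pullback along $(\gamma,i)\mapsto\gamma(e)$.

**Lemma 8.2.** Suppose that for $e=0,1$ there is a map
$$\sup\nolimits':\sum_{a:A_i}X_e^{\,C_i(a)}\to X_e$$
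that equals $\sup$ where $i=e$. Then:

1. $X$ is a fibration and a sheaf.
2. Let $Y$ be a sheaf over $\Gamma.X$, and put $Z=\sum_XY$. Given an operation (a) on $Z$ lying over that of $X$, the projection $p:Z\to X$ has a section that strictly preserves (a).

*Proof.* (1) With $\sup'$ and its own operations (b) and (c), the family $X_e$ is an algebra for $(A_i,C_i)$. Initiality gives a homomorphism $\mathrm{tr}:X_i\to X_e$. By uniqueness, it is the identity where $i=e$.

Consider a lifting problem for $X\to\Gamma$ of the form (1), starting at the end $1-e$. Applying $\mathrm{tr}$ turns it into a fibrewise problem in $X_e$, which (c) solves. The solution at the end $e$ is the extension required by Lemma 2.1(c). So $X$ is uniform, and by (b) it is a fibration.

The map $X\to X^{S^+}$ is an equivalence because $S^+$ is contractible. The map $X^{S^+}\to X^S$ is a trivial fibration by (c). So $X$ is a sheaf.

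(2) We equip $Z$ with operations (b) and (c) so that $p$ is a homomorphism. Initiality then gives the section.

For (b), lift $RZ\to RX\to X$ through $p$, extending the identity along the trivial cofibration $Z\to RZ$.

For (c), the operation of $X$ lifts in the same way, along the cofibration $j$, provided that
$$q:Z^{K'}\to Z^K\times_{X^K}X^{K'}$$
is a trivial fibration. For $\{e\}\subseteq I$ this holds because $p$ is uniform.

For $S\subseteq S^+$, the map $q$ is a fibration by Corollary 4.7(b). The projection from its target to $Z^K$ is a pullback of the trivial fibration $X^{K'}\to X^K$. The composite $Z^{K'}\to Z^K$ is a weak equivalence because $Z$ is a sheaf. So $q$ is a weak equivalence by 2-out-of-3. ∎

It remains to choose $(A,C)$ and construct $\sup'$ for each type former.

**0 and ℕ.** For 0 take $A=\emptyset$. For ℕ take $A=\{0,1\}$, with arities $\emptyset$ and $1$. These families are constant, so we can take $\sup'=\sup$.

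**W-types.** Let $A$ and $C$ be fibrations. For any fibration over $\Gamma^I\times I$, the inclusion of its part over $i=e$ is a trivial cofibration, by Corollary 4.7(a). Lifting twice therefore gives maps
$$\alpha:A_i\to A_e,\qquad\beta_a:C_e(\alpha a)\to C_i(a),$$
which are identities where $i=e$. Put $\sup'(a,u)=\sup(\alpha a,u\beta_a)$.

In these three cases, Lemma 8.2(2) is the elimination rule with its judgmental computation rule.

**Pushouts.** Let $B\xleftarrow{f}Q\xrightarrow{f'}B'$ be maps of fibrations over $\Gamma$. Take $C=\emptyset$, and let $A$ be the double mapping cylinder. Explicitly, for $\gamma\in\Gamma(c,n)$,
$$A(\gamma)=B(\gamma)\ \sqcup\ B'(\gamma)\ \sqcup\ Q(\gamma)\times\{\text{nonconstant }t:[n]\to[1]\}.$$
Operation (a) then consists of maps $\mathrm{inl}$, $\mathrm{inr}$ and a homotopy $\mathrm{glue}(q,t)$ from $\mathrm{inl}\,fq$ to $\mathrm{inr}\,f'q$.

We construct $\sup'$ for $e=1$; the other case is symmetric. Choose $\alpha:B_i\to B_1$ and $\alpha':B'_i\to B'_1$ as above. Lift the homotopy $(\gamma,i,k)\mapsto(\gamma,i\vee k)$ to a homotopy $\kappa_k$ on the total space of $Q_i$ that starts at the identity and is constant where $i=1$. By (c), there is a map $F(q,t,k)$ into $X_1$ with the following compatible values:

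| Where | $F(q,t,k)$ |
|---|---|
| $k=1$ | $\mathrm{glue}(\kappa_1q,t)$ |
| $t=0$ | $\mathrm{inl}(\alpha f\kappa_kq)$ |
| $t=1$ | $\mathrm{inr}(\alpha'f'\kappa_kq)$ |
| $i=1$ | $\mathrm{glue}(q,t)$ |

Then $\mathrm{inl}\circ\alpha$, $\mathrm{inr}\circ\alpha'$ and $F(-,-,0)$ define $\sup'$.

The path constructor is $\mathrm{glue}(q,-)$ with the empty sieve. Lemma 8.2(2) gives an eliminator whose path premise is a path in $Z$ lying over $\mathrm{glue}(q,-)$. We convert it to the usual form.

For $\xi:\mathrm{Id}_X(x,x')$, $y:Y(x)$ and $y':Y(x')$, the paths from $y$ to $y'$ over the underlying path of $\xi$ form a type, by cartesianness. For $\xi=\mathrm{refl}$ this type is equivalent to $\mathrm{Id}(y,y')$. Identity elimination, in the model of §6, gives an equivalence with $\mathrm{Id}(\xi_*y,y')$ for every $\xi$. A second application shows that, for each section $h$, this equivalence sends $h\circ\xi$ to a term propositionally equal to $\mathrm{apd}_h(\xi)$. We obtain the usual eliminator, computing judgmentally on points and propositionally on paths.

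**Sums** are the case $Q=\emptyset$.

All these families are strictly stable and have the same level as their inputs. Their fibration structures, sheaf witnesses and eliminators are made strictly stable as in §6. So every universe $U^\ell_i$ is strictly closed under them.

## 9. Proof of the main theorems

**Theorem B.** Part (1) is Theorem 4.6, and part (2) is proved in §§6–8.

For (3), assume excluded middle and choice. Every monomorphism is then a cofibration, so Theorem 4.6 gives the injective model structure. This presents presheaves of spaces on $\mathcal C$ [Lu, Proposition 4.2.4.4].

The map $S_m\to J_m$ represents the $m$-th iterated diagonal of $\ell$. By adjunction and the Yoneda lemma, a closed type $X$ is an $\ell$-sheaf exactly when
$$\mathrm{Map}(Z,X)\to\mathrm{Map}(Z\times_{J_m}S_m,X)$$
is an equivalence for all $m$ and all $Z\to J_m$. That is, $X$ is local for all base changes of all iterated diagonals of $\ell$. The main theorem of [ABFJ] says that these objects form the left exact localization generated by $\ell$. Every Grothendieck ∞-topos is a left exact localization of a presheaf ∞-topos generated by a set of maps, and a set of maps generates the same left exact localization as its coproduct. ∎

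**Theorem A.** Take $\mathcal C=1$ and $J=\emptyset$. Henry's cofibrations are among ours and the weak equivalences agree, so the identity is a Quillen equivalence. The description of the equivalences was proved in §6. Classically, the cofibrations and weak equivalences are those of Kan and Quillen, so the fibrations are the Kan fibrations. ∎

Classically, then, the contexts, underlying families, terms, Π and Σ are those of Voevodsky's model. Our identity types map to his by trivial fibrations. By Lemma 5.1, forgetting structure is a trivial fibration from $U_i$ to the universe of $V_i$-valued Kan families.

Finally, non-cofibrant contexts in Henry's sense cannot be avoided. The coherence problem of [GH] has no constructive solution that keeps their category of contexts.

**Proposition 9.1.** Suppose that the full subcategory of simplicial sets with decidable degeneracy underlies a category with families, with strictly stable Π-types satisfying β. Suppose also that the discrete simplicial set $\mathbb N$ and the codiscrete simplicial set $E$ on $\{0,1\}$ are closed types. Then it is decidable whether a binary sequence is identically zero.

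*Proof.* Let $F$ be the context given by the closed type $\prod_{\mathbb N}E$. Abstraction in the contexts $\Delta[n]$ defines a simplicial map $E^{\mathbb N}\to F$, which is injective by β. Decidability of degeneracy passes to subobjects, so it holds in $E^{\mathbb N}$. But $E^{\mathbb N}$ is codiscrete on $\{0,1\}^{\mathbb N}$, and its edge from a sequence $\alpha$ to $0$ is degenerate exactly when $\alpha=0$. ∎
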